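\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\GFF}{GFF}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\eps}{\epsilon}
\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LA}{\mathcal{A}}
\newcommand{\LB}{\mathcal{B}}
\newcommand{\LD}{\mathcal{D}}
\newcommand{\LG}{\mathcal{G}}
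\newcommand{\LL}{\mathcal{L}}
\newcommand{\LN}{\mathcal{N}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Cardy Formula for the $\CLE_4$ Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the law of the distance between two opposite sides of an arbitrary conformal rectangle in the conformally invariant metric on $\CLE_4$. The tail function is a contour integral of an explicit Fredholm determinant, which is a Painlev\'e VI tau function of the cross-ratio. The proof traps metric balls between level lines of the Gaussian free field and builds a bounded $\SLE_4$ observable from an isomonodromic deformation.
\end{abstract}

\tableofcontents

\section{Introduction}

Werner and Wu \cite{WeWu} found a way to discover the loops of $\CLE_4$ from the boundary inward, in continuous time, that needs no marked point. Wang and Wu \cite{WaWu1,WaWu2} built this exploration from level lines of the Gaussian free field ($\GFF$). Their work was a step toward proving that the discovery times are distances for a conformally invariant metric on the loops. Such a metric was constructed in unpublished work of Sheffield, Watson and Wu, and then by Kammerer, Kavvadias, Miller and Tian \cite{K1,K2,K3}, who proved that it is geodesic, unique, and determined by the loops.

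The next question is what its law is. The distance from the boundary to the loop around a given point is exponential by construction. The basic quantity that depends on a conformal modulus is the distance across a rectangle. It plays the part of the crossing probability in critical percolation, where the answer is Cardy's formula \cite{Cardy,Smirnov}. In \cite{K2} this distance is shown to satisfy an exponential tail bound.

In this paper we find its law exactly, for every conformal rectangle (Theorem \ref{thm::main}). The answer involves the sixth Painlev\'e equation. From it we obtain the behavior at short distances (Corollary \ref{cor::short}) and sharp asymptotics for long rectangles (Corollary \ref{cor::long}).

\subsection{Distance across a conformal rectangle}

Let $\Gamma$ be a non-nested $\CLE_4$ in the unit disc $\U$. Let $D$ be its metric, normalized so that the distance from $\partial\U$ to the loop around the origin has mean one. The extension of $D$ to boundary arcs is recalled in Section \ref{subsec::metric}. Given two disjoint closed arcs $A,B\subset\partial\U$, there is a unique $x\in(0,1)$ such that some conformal map from $\U$ onto $\HH$ sends $A$ to $[x,1]$ and $B$ to $[-\infty,0]$. We call $x$ the \textbf{cross-ratio} of $(A,B)$.

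With $(a)_k=a(a+1)\cdots(a+k-1)$, set
\[
m(\sigma)=\frac{\Gamma(1+2\sigma)}{\Gamma(1+\sigma)^2},\qquad
\chi(\sigma)=\frac{m'(\sigma)}{m(\sigma)},\qquad
\gamma_k(\sigma)=\frac{(1+\sigma)_k^2}{k!\,(1+2\sigma)_k}.
\]
Let $t>0$ be a non-integer, let $z$ be a large complex number, and put $\nu^2=1-1/z$. Define $\sigma=\sigma(t,z)$ and $s=s(t,z)$ by
\begin{equation}\label{eqn::sigma}
\sin\pi\sigma=\frac{\sin(\pi\nu t/2)}{\nu},\qquad
s=z\left(\frac{\cos(\pi\nu t/2)+\cos\pi\sigma}{\sin\pi\sigma}\cdot\frac{m(-\sigma)}{m(\sigma)}\right)^2,
\end{equation}
where $\sigma$ is the solution that tends to $t/2$ as $z\to\infty$. Writing $\dot\sigma$ for the derivative in $t$, set
\begin{equation}\label{eqn::upsilon}
\Upsilon(t,z)=\exp\left(-\int_0^t\sigma\big[(2\dot\sigma+1)\chi(\sigma)+(2\dot\sigma-1)\chi(-\sigma)\big]\,dt'\right).
\end{equation}
Here $\sigma=\sigma(t',z)$, and $t'$ runs along a fixed path from $0$ to $t$ in the upper half-plane. Finally, let $K$ be the operator on $\ell^2(\Z_{\ge0}\times\{\pm1\})$ with matrix
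\begin{equation}\label{eqn::kernel}
K_{k\alpha,\,l\beta}=\frac{\beta\sigma}{2}\cdot\frac{\gamma_k(\alpha\sigma)\,\gamma_l(\beta\sigma)}{k+l+1+(\alpha+\beta)\sigma}\cdot s^{\beta/2}\,x^{l+1/2+\beta\sigma}.
\end{equation}
Since $\gamma_k(\sigma)\to m(\sigma)$, this operator is Hilbert--Schmidt. The function
\[
\tau(t,z;x)=\Upsilon(t,z)\,x^{\sigma^2}\det(1-K^2)
\]
does not depend on the choice of $\nu$ or $s^{1/2}$.

\begin{theorem}\label{thm::main}
Suppose that $(A,B)$ has cross-ratio $x\in(0,1)$. The function $t\mapsto\PP[D(A,B)>t]$ is real analytic on $[0,\infty)$. For every non-integer $t>0$ and all large enough $R$,
\begin{equation}\label{eqn::main}
\PP[D(A,B)>t]=\frac{1}{2\pi i}\oint_{|z|=R}\Upsilon(t,z)\,x^{\sigma^2}\det(1-K^2)\,\frac{dz}{z}.
\end{equation}
\end{theorem}

\begin{remark}
As a function of $x$, the integrand $\tau$ is the isomonodromic tau function of a $2\times2$ Fuchsian system with four nilpotent residues (Proposition \ref{prop::gluing}). Thus $\zeta=x(x-1)\partial_x\log\tau$ solves the sigma form of Painlev\'e VI with all parameters zero:
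\[
\big(x(x-1)\zeta''\big)^2+4\zeta'\,(x\zeta'-\zeta)\,\big((x-1)\zeta'-\zeta\big)=0.
\]
The variables $t$ and $z$ are coordinates on the space of monodromy data.
\end{remark}

\subsection{Short distances and long rectangles}

The first consequence involves Rogers' dilogarithm $\mathrm{L}(y)=\Li_2(y)+\frac12\log y\log(1-y)$.

\begin{corollary}\label{cor::short}
Fix $x\in(0,1)$. As $t\downarrow0$,
\[
\PP[D(A,B)\le t]=\frac{t^2}{4}\log\frac1x+\frac{t^3}{3}\,\mathrm{L}(1-x)+O(t^4).
\]
\end{corollary}

The second concerns the limit $x\to0$, in which $A$ and $B$ are the long sides of a thin rectangle. With $\psi$ the digamma function, set
\[
\LN(t)=\Upsilon(t,\infty)=\exp\left(-2\int_0^t v\,\big[\psi(1+v)-\psi(1+v/2)\big]\,dv\right).
\]

\begin{corollary}\label{cor::long}
For every non-integer $t>0$, as $x\to0$,
\[
\PP[D(A,B)>t]=\LN(t)\,x^{t^2/4}\big(1+O(x^{1/2})\big).
\]
Moreover, $\PP\big[\sqrt{\log(1/x)}\,D(A,B)>y\big]\to e^{-y^2/4}$ for every $y\ge0$.
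\end{corollary}

\subsection{Relation to previous works and outline}

The closest earlier exact result is due to Lupu and Werner \cite{LW}. They studied the local time pseudo-metric of the $\GFF$ on a metric graph, which they conjectured to approximate $D$. When the boundary values are zero and the whole boundary is split into two sets, they showed that the distance between the two sets has a Rayleigh law. For exact laws attached to a single $\CLE_4$ loop, see \cite{ALS}. A rectangle has two further sides, which are neither source nor target. Corollary \ref{cor::short} shows that the law is then not Rayleigh, and Corollary \ref{cor::long} shows that the Rayleigh law returns when these sides are far apart.

That isomonodromic deformations give local martingales for $\SLE_4$ is a discovery of Dub\'edat \cite{Dub}; see also \cite{BC,DKP}. Our determinant is the case of zero local exponents of the determinant of Gavrylenko and Lisovyy \cite{GL}. We derive it by the method of Widom \cite{Widom} and of Cafasso, Gavrylenko and Lisovyy \cite{CGL}. Derivatives of tau functions with respect to the monodromy were studied by Bertola \cite{Ber}.

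Two ideas are new here. First, we put the singularities at the corners of the rectangle and let the monodromy move with the radius of the metric ball. Second, the resulting local martingales are unbounded, and they blow up as the curve approaches $B$. The unbounded term is holomorphic outside the contour and vanishes at $z=\infty$, so the integral in \eqref{eqn::main} removes it.

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec::balls}, we recall the properties of $D$ proved in \cite{K1,K2,K3} and the level line coupling of \cite{WaWu2}. We show that growing the ball around $A$ for a short time is almost the same as drawing one level line.
\item In Section \ref{sec::observable}, we construct the observable and prove that it is bounded. This section uses no probability.
\item In Section \ref{sec::proofs}, we evaluate the observable along the level line, and prove Theorem \ref{thm::main} and Corollaries \ref{cor::short} and \ref{cor::long}.
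\end{itemize}

\section{Metric balls and level lines}\label{sec::balls}

\subsection{The $\CLE_4$ metric}\label{subsec::metric}

The loops of $\Gamma$ are simple and disjoint, they avoid $\partial\U$, and only finitely many have diameter above any given positive size \cite{ShW}. A \textbf{filled loop} is a loop together with its interior.

We use the definitions of \cite[Section 1.3]{K2}. For $L\in\Gamma$, the ball $\LB_t(L)$ is the closure of the union of the filled loops $L'$ with $D(L,L')\le t$. For $E,F\subset\overline\U$, set $D(L,E)=\inf\{t:\LB_t(L)\cap E\ne\emptyset\}$. Let $\LB_t(E)$ be the closure of the union of $E$ and the filled loops $L$ with $D(L,E)\le t$, and set
\[
D(E,F)=\inf\{t:\LB_t(E)\cap F\neq\emptyset\}.
\]
Note that $D(L,E)\le D(L,L')+D(L',E)$.

A path that avoids the interiors of the loops is \textbf{admissible} if the points lying on loops are dense in it. Its length is the supremum of $\sum_jD(L_{j-1},L_j)$ over finite sequences of loops that it meets in order. For $V\subset\U$, the \textbf{internal metric} $D(\cdot,\cdot;V)\ge D$ is the infimum of the lengths of admissible paths in $V$. We write $V^\star$ for $V$ minus the closure of the union of the filled loops not contained in $V$.

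\begin{proposition}\label{prop::axioms}
The pair $(\Gamma,D)$ has the following properties.
\begin{enumerate}
\item[(1)] Its law is conformally invariant. The balls $\LB_t(\partial\U)$ and the labels $D(L,\partial\U)$ are the explored sets and the discovery times of the exploration of \cite{WeWu}.
\item[(2)] Let $E$ and $F$ be disjoint, each a loop or a deterministic arc. They are joined by a \textbf{geodesic}, that is, an admissible path of length $D(E,F)=D(F,E)$. The balls $\LB_t(E)$ are connected and right-continuous in $t$ for the Hausdorff distance. If $\LB_t(E)$ meets $\LB_{t'}(F)$, then $D(E,F)\le t+t'$.
\item[(3)] A geodesic between two loops avoids $\partial\U$, and its points that lie on no loop form a set of Hausdorff dimension zero. In particular, its non-constant subpaths are admissible.
\item[(4)] Let $V\subset\U$ be a deterministic simply connected domain and let $I$ be a deterministic arc. Condition on the loops not contained in $V$ and on the balls $\LB_t(I)$ for $t\le D(I,\partial V^\star)$. Then, in each component of $V^\star$, the loops and the internal metric have the law of a $\CLE_4$ in that component with its metric.
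\end{enumerate}
\end{proposition}
\begin{proof}
\cite[Section 1.3]{K1}, \cite[Section 1.4]{K2} and \cite[Section 1.4]{K3}.
\end{proof}

\begin{lemma}\label{lem::ends}
Let $I$ be a deterministic arc, and let $F$ be a loop or a disjoint deterministic arc with $D(I,F)<\infty$. There are loops $L_j,L_j'$ with $D(L_j,L_j')\le D(I,F)$ and with the following properties. Both $D(L_j,I)$ and the Euclidean distance from $L_j$ to $I$ tend to zero. The same holds for $L_j'$ and $F$ when $F$ is an arc, and $L_j'=F$ when $F$ is a loop.
\end{lemma}
\begin{proof}
Take a geodesic from $I$ to $F$, and loops $L_j$ that meet it at points converging to its starting point. After passing to a subsequence, the meeting times are monotone, so $\sum_jD(L_j,L_{j+1})<\infty$. Since balls are closed, $D(L_j,I)\le\sum_{i\ge j}D(L_i,L_{i+1})\to0$. If $F$ is an arc, choose $L'_j$ in the same way. Any two loops on the geodesic are within distance $D(I,F)$.
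\end{proof}

\subsection{Domain Markov property of the ball around an arc}

Fix the arc $B$. For a compact connected set $S\subset\overline\U$ that contains an arc and avoids $B$, let $\omega_S(w)$ be the probability that Brownian motion from $w$, stopped on $\partial\U$, meets $S$. Define
\[
X(S)=\pi\int_B\partial_n\omega_S,
\]
where $\partial_n$ is the inward normal derivative. Put $X(S)=\infty$ if $S$ meets $B$. The quantity $X(S)$ is conformally invariant, increasing in $S$, and continuous along decreasing sequences. The component of $\U\setminus S$ adjacent to $B$ is a conformal rectangle, in which the side opposite to $B$ lies on $S$. Its cross-ratio is $e^{-X(S)}$. In particular, $X(A)=\log(1/x)$.

Write
\[
u(t,X)=\PP[D(A,B)>t]\quad\text{when }X(A)=X,\qquad u^+(t,X)=\lim_{X'\downarrow X}u(t,X').
\]
Both functions are non-increasing in each variable. \emph{All functions of $X$ are set to zero at $X=\infty$.} Put $X_\eps=X(\LB_\eps(A))$. No loop is at distance zero from $\partial\U$, so $\LB_0(A)=A$. By right-continuity,
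\begin{equation}\label{eqn::start}
X_\eps\downarrow X(A)\text{ almost surely as }\eps\downarrow0,\qquad\text{and hence}\quad u(0,\cdot)=1\text{ on }(0,\infty).
\end{equation}

\begin{proposition}\label{prop::markov}
For all $\eps>0$ and $t\ge0$,
\[
\E[u^+(t,X_\eps)]\le u(t+\eps,X(A))\le\E[u(t,X_\eps)].
\]
\end{proposition}
\begin{proof}
Write $\delta=D(A,B)$. Let $S_n$ be the part of $\overline\U$ covered by the closed dyadic squares of side $2^{-n}$ that meet $\LB_\eps(A)$. Let $\hat S_n$ be the union of $S_n$ and the filled loops that meet it. These sets are compact, connected and decreasing in $n$. A loop that meets $\LB_\eps(A)$ belongs to it, by Proposition \ref{prop::axioms}(2). Local finiteness then gives $\bigcap_n\hat S_n=\LB_\eps(A)$.

Suppose that $S_n\cap B=\emptyset$. Let $V$ and $O_n$ be the components adjacent to $B$ of $\U\setminus S_n$ and $\U\setminus\hat S_n$. Then $O_n$ is a component of $V^\star$. Let $A_n$ be its side on $\hat S_n$, and let $\delta_n$ be the distance from $A_n$ to $B$ for the internal metric of $O_n$. The set $S_n$ takes finitely many values. The event that it takes a given value is determined by the balls around $A$ before they reach the corresponding $\overline V$. Thus Proposition \ref{prop::axioms}(4) gives
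\begin{equation}\label{eqn::locality}
\PP[S_n\cap B=\emptyset,\ \delta_n>t]=\E[u(t,X(\hat S_n))].
\end{equation}

\textit{First}, we show that $\delta_n\le\delta-\eps$. We may assume that $\delta<\infty$. Take $L_j,L_j'$ from Lemma \ref{lem::ends} for $(A,B)$, and a geodesic from $L_j$ to $L'_j$. For large $j$, it starts outside $O_n$ and ends inside. It avoids $\partial\U$, so its last entrance into $O_n$ is through $A_n$. Every loop $L$ met after this time has $D(L,A)>\eps$, and therefore
\[
D(L,L_j';O_n)\le D(L_j,L_j')-D(L_j,L)\le\delta-\eps+D(L_j,A).
\]
Such loops $L$ accumulate on $A_n$. So the internal ball around $A_n$ of radius $\delta-\eps+D(L_j,A)$ contains $L_j'$. Letting $j\to\infty$ proves the claim.

\textit{Next}, we show that, if $\delta>t+\eps$, then $S_n\cap B=\emptyset$ and $\delta_n>t$ for all large $n$. Choose $\theta>0$ with $\delta>t+\eps+\theta$. The ball $\LB_{t+\theta}(B)$ is disjoint from $\LB_\eps(A)$, hence from $\hat S_n$ for large $n$. Suppose that $\delta_n\le t$. Apply Lemma \ref{lem::ends} in $O_n$ and use $D\le D(\cdot,\cdot;O_n)$. This gives loops that approach $A_n$ and lie within distance $t+o(1)$ of $B$, a contradiction.

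Combining these two facts with \eqref{eqn::locality} and $X(\hat S_n)\downarrow X_\eps$, we obtain the two inequalities.
\end{proof}

\subsection{Comparison with level lines}

From now on, $\eps=2^{-k}$ with $k\ge5$. Couple $(\Gamma,D)$ with a zero-boundary $\GFF$ $h$ so that the balls around $\partial\U$ are given by the upward continuum exploration process of $h$ \cite[Section 3.2]{WaWu2}. Let $2\lambda$ be the height gap. For an arc $I$, let $\eta_I$ be the level line of $h$ with height $-\lambda+2\lambda\eps$ that joins the endpoints of $I$ and has $I$ on its right. It is a simple curve with the law of $\SLE_4(-2\eps;2\eps-2)$, and it hits both sides of the boundary arbitrarily close to its target \cite{WaWu1}. A \textbf{crosscut} of $\eta_I$ is a component of $\eta_I\cap\U$.

\begin{lemma}\label{lem::barrier}
Let $H$ be a component of $\U\setminus\eta_I$ to the left of $\eta_I$, and let $\eta^H$ be the arc of $\eta_I$ on its boundary. There is a component $W\subset H$ of $\U\setminus\LB_\eps(\partial\U)$ that contains a neighborhood in $H$ of every point of $\eta^H$ other than its two endpoints.
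\end{lemma}
\begin{proof}
Given $\eta_I$, the field in $H$ has boundary value $-2\lambda\eps$ on $\eta^H$ and $0$ elsewhere. Run its level line of the same height from the end of $\eta^H$ back to the start. This curve does not hit the interior of $\eta^H$ \cite[Lemma 2.2.1]{WaWu2}. The two curves form a counterclockwise loop, with interior $W$. It is the level loop of $h$ with height $-\lambda+2\lambda\eps$ targeted at any rational point of $W$ \cite[Lemma 2.2.3]{WaWu2}. Such a loop is kept by every dyadic refinement of the upward sequence of level loops. It is therefore the boundary of the unexplored component at time $\eps$ \cite[Section 3.2]{WaWu2}; see also \cite{AS}.
\end{proof}

We will use the following consequences.
\begin{enumerate}
\item[(a)] Every crosscut of $\eta_I$ lies in $\LB_\eps(\partial\U)$, since it lies on some $\partial W$.
\item[(b)] A connected subset of $\U\cap\LB_\eps(\partial\U)$ cannot meet both $H$ and $\U\setminus H$. Nor can it meet both sides of a crosscut. In either case it would meet $W$.
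\end{enumerate}
We add one fact about geodesics.
\begin{enumerate}
\item[(c)] If $D(L,\partial\U)\le\eps$, there is a path in $\U\cap\LB_\eps(\partial\U)$ that starts on $L$ and converges to a point $p\in\partial\U$ with $D(L,\{p\})\le\eps$.
\end{enumerate}
To see (c), take a geodesic from $L$ to the nearer of two fixed half-circles, and stop it when it first meets $\partial\U$. The whole geodesic lies in the ball of radius $\eps$ around each loop that it meets.

\begin{lemma}\label{lem::sandwich}
Let $I$ be a deterministic arc disjoint from $B$.
\begin{enumerate}
\item[(1)] If $A$ lies in the interior of $I$, then $X_{\eps'}\le X(I\cup\eta_I)$ for every $\eps'<\eps$.
\item[(2)] If $I\subset A$, then $X_\eps\ge X(I\cup\eta_I)$ on the event $\{\eta_I\cap\partial\U\subset A\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\eta_I$ avoids $B$. Let $H$ be the component of $\U\setminus\eta_I$ adjacent to $B$.

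\textit{First}, we prove (1). Suppose that $D(L,A)\le\eps'$. Take $L_j$ from Lemma \ref{lem::ends} for $(A,L)$, and a geodesic $P_j$ from $L_j$ to $L$. For large $j$, every loop on $P_j$ is within distance $\eps$ of $A$. So $L_j\cup P_j\cup L$ is a connected subset of $\U\cap\LB_\eps(\partial\U)$. By compactness, all points of $H$ close enough to $A$ lie in $W$. Hence $L_j$ has a point outside $H$, and (b) shows that $L$ avoids $H$. Thus $\LB_{\eps'}(A)\subset\overline{\U\setminus H}$.

\textit{Next}, we prove (2). By (a), each $y\in\eta^H\cap\U$ is a limit of points of filled loops $L$ with $D(L,\partial\U)\le\eps$. Those that come close to $y$ avoid $W$, so they lie outside $H$ by (b). By (b) again, the path in (c) stays outside $H$. It ends in $\overline{\U\setminus H}\cap\partial\U\subset A$. Hence $D(L,A)\le\eps$, and $\LB_\eps(A)\supset A\cup\eta^H$.
\end{proof}

\begin{lemma}\label{lem::thin}
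For every $t>0$, we have $u(t,X)\to0$ as $X\to\infty$.
\end{lemma}
\begin{proof}
Choose $\eps\le t/2$ and work in $\HH$ with $I=[0,\infty]$. Almost surely, $\eta_I$ has three nested crosscuts that join $\R_-$ to $\R_+$. The closed region between the innermost and the outermost one meets $\R$ in a compact subset of $\R\setminus\{0\}$. Let $A=[1/R,R]$ and $B=-A$. With probability tending to one as $R\to\infty$, this compact set lies in $A\cup B$.

On this event, (a), (b) and (c) show that the closure of the middle crosscut is covered by the closed sets $\LB_\eps(A)$ and $\LB_\eps(B)$. It is connected and meets both. So the two balls meet, and $D(A,B)\le2\eps$.
\end{proof}

\subsection{Estimates for one level line}\label{subsec::sde}

Work in $\HH$ with $I=[0,\infty]$ and $B\subset(-\infty,0)$. Let $\mathsf t$ be the capacity time of $\eta_I$, let $\mathsf W$ be its driving function, and let $V^L\le\mathsf W\le V^R$ be the force points. For a standard Brownian motion $\mathsf B$,
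\begin{equation}\label{eqn::sle}
d\mathsf W=2\,d\mathsf B+\eps\,dV^L+(1-\eps)\,dV^R,\qquad dV^{L}=\frac{2\,d\mathsf t}{V^L-\mathsf W},\qquad dV^{R}=\frac{2\,d\mathsf t}{V^R-\mathsf W}.
\end{equation}
We run the curve up to the time $T$ at which it hits $B$ or disconnects $B$ from $\infty$. Let $[b_1,b_2]$ be the image of $B$ under the Loewner map. The map $w\mapsto(w-b_2)/(w-b_1)$ sends $(V^L,\mathsf W,V^R,\infty)$ to points $x\le y_1\le y_2<1$, which now depend on time. Set
\[
\ell_1=\log\frac{y_1}{x},\quad \ell_2=\log\frac{y_2}{y_1},\quad \ell_3=\log\frac1{y_2},\qquad
X=\ell_1+\ell_2+\ell_3,\quad\Lambda=\ell_1+\ell_2,\quad\Theta=\ell_2+\ell_3.
\]
Then $X=X(I\cup\eta_I[0,\mathsf t])$ increases from $X(I)$ to $X(I\cup\eta_I)$. If the curve hits $B$, then $X\to\infty$ as $\mathsf t\uparrow T$. Otherwise $\Theta\to0$, because the small arc $\eta_I[\mathsf t,T]$ separates $B$ from the boundary to the right of the tip.

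Put $\mathsf k=(\mathsf W-b_2)^{-1}-(\mathsf W-b_1)^{-1}>0$ and $dM=-2\mathsf k\,d\mathsf B$. Loewner's equation and It\^o's formula give $dX=-\mathsf k\,dV^L$, $d\ell_3=-\mathsf k\,dV^R$ and $d\Theta=-\mathsf k\,d\mathsf W$. Therefore
\begin{equation}\label{eqn::sde}
d\Lambda=\mathsf k\,(dV^R-dV^L)=dX+|d\ell_3|,\qquad d\ell_2=dM+\eps\,d\Lambda,\qquad d\la M\ra=2q\,dX,
\end{equation}
where
\[
q=\mathsf k\,(\mathsf W-V^L)=\frac{(1-e^{-\Theta})(1-e^{-\ell_1})}{1-e^{-X}}\le1.
\]
In particular, $\Lambda$ increases strictly and continuously from $0$ to $X(I\cup\eta_I)$.

\begin{lemma}\label{lem::estimates}
\begin{enumerate}
\item[(1)] If $X(I)\ge1$, then $\PP[\eta_I\cap B\neq\emptyset]\le30\,\eps^2X(I)$.
\item[(2)] For each $c>0$, the expectation of $\int_0^Te^{-c\Lambda}\Theta^{-1/2}d\Lambda$ is bounded, uniformly in $\eps$ and in $X(I)$ in a compact subset of $(0,\infty)$.
\end{enumerate}
\end{lemma}
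\begin{proof}
\textit{First}, we prove (1). Since $d\ell_1=(1-\eps)d\Lambda-dM$, the drift of $e^{-\ell_1/2}$ is at most $-\frac18e^{-\ell_1/2}d\Lambda$. Hence $\E\int_0^Te^{-\ell_1}d\Lambda\le8$.

Let $Z=\ell_2+\eps\ell_3$. Then $dZ=dM+\eps\,dX$ and $\eps\Theta\le Z\le\Theta$, and $Z$ starts from $\eps X(I)$. If the curve hits $B$, then $X\to\infty$ and $M=o(X)$, so $Z\to\infty$. Set $\varphi(Z)=\eps\int_0^Z(e^v-1)^{-\eps}dv$. The drift of $\varphi(Z)$ is
\[
\eps\varphi'(Z)\Big(1-\frac{q}{1-e^{-Z}}\Big)dX
\le\eps\varphi'(Z)\frac{e^{-\ell_1}(1-e^{-\Theta})}{1-e^{-X}}\,dX
\le\frac{2\eps^2e^{-\ell_1}}{1-e^{-1}}\,d\Lambda.
\]
In the last step we used $\varphi'(Z)(1-e^{-\Theta})\le\eps Z^{-\eps}\min(1,Z/\eps)\le\eps^{1-\eps}\le2\eps$. Since $\varphi(\eps X(I))\le3\eps^2X(I)$ and $\varphi(\infty)\ge1$, optional stopping gives (1).

\textit{Next}, we prove (2). The drift of $\sqrt\Theta$ is
\[
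\frac{1}{2\sqrt\Theta}\Big[\Big(\eps-\frac{q}{2\Theta}\Big)dX-(1-\eps)|d\ell_3|\Big].
\]
Let $\theta_0=\min(1,X(I)/2)$. If $\Theta\le\theta_0$, then $\ell_1\ge X/2$ and $q/(2\Theta)\ge0.15$, so the drift is at most $-\frac1{20}\Theta^{-1/2}d\Lambda$. Otherwise it is at most $\theta_0^{-1/2}d\Lambda$. Optional stopping for the nonnegative process $e^{-c\Lambda}\sqrt\Theta$ gives (2).
\end{proof}

Define the \textbf{one-step operator} by
\[
Q_\eps f(X)=\E\big[f(X(I\cup\eta_I))\big]\qquad\text{when }X(I)=X.
\]
It is positive, it has mass at most one, and $Q_\eps f(X)$ depends only on the values of $f$ on $[X,\infty)$.

\begin{proposition}\label{prop::onestep}
The following hold as $\eps\to0$, uniformly for $t\ge0$ and for $X$ in a compact subset of $(0,\infty)$.
\begin{enumerate}
\item[(1)] $u^+(t+\eps-\eps^2,X)\ge Q_\eps[u^+(t,\cdot)](X+2\eps^2)$.
\item[(2)] $u(t+\eps,X)\le Q_\eps[u(t,\cdot)](X-2\eps^2)+O(\eps^2\log(1/\eps))$.
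\item[(3)] If $X(I)=X$, then $X(I\cup\eta_I)-X\to0$ in probability.
\end{enumerate}
\end{proposition}
\begin{proof}
For (1), take $A$ in the interior of $I$ with $X(A)=X+\eps^2$ and $X(I)=X+2\eps^2$. Then combine Proposition \ref{prop::markov} with Lemma \ref{lem::sandwich}(1).

For (2), take $A=[e^{-X},1]$, $B=[-\infty,0]$ and $I=[e^{-X+\eps^2},e^{-\eps^2}]$. Apply Lemma \ref{lem::estimates}(1) with the closure of the complement of $A$ in place of $B$. Relative to that arc, the parameter of $I$ is $4\log(1/\eps)+O(1)$. So the event in Lemma \ref{lem::sandwich}(2) fails with probability $O(\eps^2\log(1/\eps))$. Now use Proposition \ref{prop::markov}.

For (3), it is enough to treat a sequence along which $X(I)$ converges to some $X'$. Fix $A$ with $X(A)$ slightly larger than $X'$, and place the arcs $I$ in a compact part of its interior. With probability tending to one, $X(I)\le X(I\cup\eta_I)\le X_\eps$. We conclude by \eqref{eqn::start}.
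\end{proof}

\section{An isomonodromic observable}\label{sec::observable}

For $a,b\in\C^2$, write $\la a,b\ra=a_1b_2-a_2b_1$. Let $\sJ=\diag(1,-1)$, and let $\sP$ be the matrix that swaps the two coordinates. We also label the first and second coordinates by $+1$ and $-1$. Write $m_\pm=m(\pm\sigma)$. The reflection formula gives $m_+m_-=\tan(\pi\sigma)/(\pi\sigma)$.

\subsection{The three-point system}

For $0<|\sigma|<1/2$, consider
\[
\Phi'=\Big(\frac{\LA_0}{w}+\frac{\LA_1}{w-1}\Big)\Phi,\qquad
\LA_0=\frac\sigma2\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\quad
\LA_1=\frac\sigma2\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.
\]
Both residues are nilpotent, and their sum is $\sigma\sJ$. Let $\Phi(w)=\Psi(w)w^{\sigma\sJ}$ be the solution on $\C\setminus(-\infty,1]$ for which $\Psi$ is holomorphic off $[0,1]$ and $\Psi(\infty)=1$. It has determinant one. Denote its columns by $\Phi_+$ and $\Phi_-$.

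\begin{lemma}\label{lem::threepoint}
\begin{enumerate}
\item[(1)] Let $v_L=(m_+,-m_-)$. The solution $f=\Phi v_L$ is holomorphic at $w=1$, with $f(1)=(1,-1)$. The monodromy of $\Phi$ around $1$ is $1+\pi i\sigma\la v_L,\cdot\ra v_L$.
\item[(2)] For $|w|,|w'|>1$, the $(\alpha,\beta)$ entry of $(\Psi(w)^{-1}\Psi(w')-1)/(w'-w)$ is
\[
\sum_{k,l\ge0}d_{k\alpha,l\beta}\,w^{-k-1}w'^{-l-1},\qquad
d_{k\alpha,l\beta}=\frac{\alpha\sigma}{2}\cdot\frac{\gamma_k(\alpha\sigma)\gamma_l(-\beta\sigma)}{k+l+1+(\alpha-\beta)\sigma}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For a vector solution, let $\mathsf g$ and $\mathsf h$ be the sum and the difference of its two coordinates. The system reads $w\mathsf g'=\sigma\mathsf h$ and $(w-1)\mathsf h'=\sigma\mathsf g$.

The solution that is holomorphic at $1$, with value $(1,-1)$, has $\mathsf h=2\,{}_2F_1(\sigma,-\sigma;1;1-w)$. The columns $\Phi_\pm$ have $\mathsf h_\pm=\pm w^{\pm\sigma}{}_2F_1(\mp\sigma,1\mp\sigma;1\mp2\sigma;1/w)$. Gauss's connection formula gives $\mathsf h=m_+\mathsf h_+-m_-\mathsf h_-$. Near $1$ we have $\Phi=G(w)(w-1)^{n/2\pi i}$, with $G$ holomorphic and $n=2\pi i\,G(1)^{-1}\LA_1G(1)$. Since $\LA_1=\frac\sigma2\la f(1),\cdot\ra f(1)$, this proves (1).

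For (2), multiply the kernel by $w^{-\sigma\sJ}$ on the left and by $w'^{\sigma\sJ}$ on the right, and apply $w\partial_w+w'\partial_{w'}+1$. By the differential equation, the result is
\[
-\frac{\Phi(w)^{-1}\LA_1\Phi(w')}{(w-1)(w'-1)},\qquad\text{with $(\alpha,\beta)$ entry}\quad
-\frac{\alpha\sigma}2\cdot\frac{\mathsf g_{-\alpha}(w)}{w-1}\cdot\frac{\mathsf g_\beta(w')}{w'-1}.
\]
Now use $\mathsf g_\pm/(w-1)=\mathsf h_\pm'/\sigma=\sum_k\gamma_k(\mp\sigma)w^{\pm\sigma-k-1}$ and compare coefficients.
\end{proof}

\subsection{The four-point system and its tau function}

Until Section \ref{subsec::conclusion} we only need small values of $t$. Fix $x_*\in(0,1)$ and put $X_*=\log(1/x_*)$. Write $\LD=\det(1-K^2)$.

\begin{lemma}\label{lem::parameters}
There are $r,t_0>0$ such that the following hold for complex $|t|\le t_0$.
\begin{enumerate}
\item[(1)] The functions $\sigma$, $\Upsilon$ and $1/s$ are holomorphic in $(t,z)$ for $|z|\ge r$, including at $z=\infty$, where $\sigma=t/2$ and $1/s=0$. Moreover $|\sigma|\le1/50$, and $\operatorname{Re}\sigma^2\ge t^2/8$ when $t$ is real.
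\item[(2)] For $x\le x_*$, the determinant $\LD$ is holomorphic in $(t,z)$ for $r\le|z|<\infty$. On $|z|=r$ it does not vanish, and $\LD=1+O(x^{1-2|\sigma|})$ uniformly.
\end{enumerate}
\end{lemma}
\begin{proof}
The right-hand sides in \eqref{eqn::sigma} are even in $\nu$, and $|\nu^2|\le1+1/r$. For fixed $r$ and small $t_0$ we get $\sigma=\frac t2(1+O(t^2/r))$, and (1) follows.

The operator $K$ depends on $s$ only through $p_\pm=\sigma s^{\pm1/2}$. Here $p_+p_-=\sigma^2$, while $p_+^2$ is holomorphic, does not vanish, and equals $4z/\pi^2$ at $t=0$. Also
\[
\|K\|_{\mathrm{HS}}\le C(x_*)\,(|p_+|+|p_-|)\,x^{1/2-|\sigma|}.
\]
Choose $r$ and then $t_0$ so small that this is below $1/2$ on $|z|=r$. This gives (2).
\end{proof}

For $|t|\le t_0$ and $X=\log(1/x)\ge X_*$, define the \textbf{candidate}
\[
\tilde u(t,X)=\frac1{2\pi i}\oint_{|z|=r}\tau(t,z;x)\,\frac{dz}z.
\]
It is smooth, holomorphic in $t$, and real for real $t$. At $t=0$, the function $\tau$ is entire in $z$ and equals $1$ at $z=0$. For any $t$, the average of $\Upsilon x^{\sigma^2}$ over the circle is its value at $z=\infty$. Hence, uniformly,
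\begin{equation}\label{eqn::candidate}
\tilde u(0,X)=1,\qquad\tilde u(t,X)=\LN(t)\,e^{-t^2X/4}+O(e^{-X/2}).
\end{equation}

Now let $t\in(0,t_0]$, $|z|=r$ and $x\le x_*$. With $S=\diag(s^{-1/2},s^{1/2})$, put
\[
\Phi_L(w)=x^{\sigma\sJ}\Phi(w/x)=\Psi_L(w)w^{\sigma\sJ},\qquad
\Phi_R(w)=S\sP\,\Phi(1/w)\,\sP S^{-1}=\Psi_R(w)w^{\sigma\sJ}.
\]
Then $\Psi_L$ is holomorphic for $|w|>x$, and $\Psi_R$ for $|w|<1$. The solution $\Phi_Lv_L$ is holomorphic at $x$. The solution $\Phi_Rv_R$ is holomorphic at $1$, where
\[
v_R=S\sP v_L=(-s^{-1/2}m_-,\ s^{1/2}m_+).
\]

\begin{proposition}\label{prop::gluing}
There are holomorphic matrices $E_+$ on $\{|w|<1\}$ and $E_-$ on $\{|w|>x\}\cup\{\infty\}$, of determinant one and with $E_-(\infty)=1$, such that
\[
Y:=E_+\Phi_L=E_-\Phi_R.
\]
The matrix $\LA=Y'Y^{-1}$ defines a Fuchsian system with nilpotent residues at $0,x,1,\infty$, whose monodromy does not depend on $x$. Moreover,
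\begin{equation}\label{eqn::jmu}
\partial_x\log\tau=\Res_{w=x}\tfrac12\tr\LA(w)^2.
\end{equation}
\end{proposition}
\begin{proof}
Fix a circle centered at the origin in $\{x<|w|<1\}$. On $\C^2$-valued $L^2$ functions on this circle, let $\Pi_+$ and $\Pi_-$ project onto the nonnegative and the negative powers of $w$. Let $\sT(G)=\Pi_+G\Pi_+$ be the Toeplitz operator. Put $G=\Psi_R\Psi_L^{-1}$.

\textit{First}, we construct $E_\pm$. We have
\[
\sT(\Psi_R^{-1})\,\sT(G)\,\sT(\Psi_L)=1+\mathsf{ad},\qquad
\mathsf a=\Pi_+\Psi_R^{-1}\Pi_+\Psi_R\Pi_-,\quad\mathsf d=\Pi_-\Psi_L^{-1}\Pi_+\Psi_L\Pi_+.
\]
With respect to $dw'/2\pi i$, the operators $\mathsf a$ and $\mathsf d$ have the kernel of Lemma \ref{lem::threepoint}(2), with $\Psi_R$ and $\Psi_L$ in place of $\Psi$. In the bases $w^k$ and $w^{-k-1}$, their matrices are therefore
\[
\mathsf a_{k\alpha,l\beta}=-s^{(\beta-\alpha)/2}\,d_{k(-\alpha),\,l(-\beta)},\qquad
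\mathsf d_{k\alpha,l\beta}=x^{k+l+1+(\alpha-\beta)\sigma}\,d_{k\alpha,l\beta}.
\]
After reversing the signs of its two outer labels, $\mathsf{ad}$ is conjugate to $-K^2$ by $\diag(\alpha s^{\alpha/2})$. Thus $\det(1+\mathsf{ad})=\LD\ne0$, and $\sT(G)$ is invertible. This is equivalent to the Wiener--Hopf factorization $G=E_-^{-1}E_+$. The factors extend across the annulus and depend analytically on the parameters. They have determinant one by Liouville's theorem. The singularities and the monodromy of $Y$ are those of $\Phi_L$ and $\Phi_R$.

\textit{Next}, we prove \eqref{eqn::jmu}. Let $\LA_1^L=x^{\sigma\sJ}\LA_1x^{-\sigma\sJ}$ and
\[
\Xi=(\partial_x\Psi_L)\Psi_L^{-1}=-\frac{\LA_1^L}{w-x}.
\]
Using $\partial_xG=-G\Xi$ and $\sT(G)^{-1}=\sT(E_+^{-1})\sT(E_-)$, we get
\[
\partial_x\log\LD=\tr\big[\sT(\Xi)-\sT(E_+^{-1})\sT(E_+\Xi)\big]=-\tr\big[(E_+^{-1}\Pi_+E_+-\Pi_+)\,\Xi\big].
\]
The operator in parentheses has a smooth kernel, equal to $E_+^{-1}E_+'$ on the diagonal. By the residue theorem, $\partial_x\log\LD=\tr(\LA_1^LE_+^{-1}E_+'(x))$. On the other hand, since $Y=E_+\Phi_L$, the residue in \eqref{eqn::jmu} equals this quantity plus $\tr(\LA_0\LA_1)/x=\sigma^2/x$.
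\end{proof}

Equation \eqref{eqn::jmu} says that $\tau$ is the tau function of Jimbo, Miwa and Ueno \cite{JMU}. We may move the singularities $0,x,1,\infty$ to finite points $a_1,\dots,a_4$ by a M\"obius map. We then regard $\tau$ as a function of these points through their cross-ratio, and normalize $Y(\infty)=1$ by a left multiplication. If $\LA^{(j)}$ is the residue at $a_j$, then
\begin{equation}\label{eqn::schlesinger}
\partial_{a_j}Y=-\frac{\LA^{(j)}}{w-a_j}Y,\qquad\frac12\tr\LA(w)^2=\sum_j\frac{\partial_{a_j}\log\tau}{w-a_j}.
\end{equation}
The first equation expresses that the monodromy is constant. In the second, both sides are quadratic differentials on the sphere with at most simple poles at the $a_j$. Such differentials form a one-dimensional space, and the residues at $a_2$ agree by \eqref{eqn::jmu}.

\subsection{The derivative in $t$}

Put $\hat s=s\,m_+^2/m_-^2$. From \eqref{eqn::sigma} we have $\cos^2(\pi\nu t/2)-\cos^2\pi\sigma=z^{-1}\sin^2\pi\sigma$. Hence
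\begin{equation}\label{eqn::flow}
\hat s=\frac{\cos(\pi\nu t/2)+\cos\pi\sigma}{\cos(\pi\nu t/2)-\cos\pi\sigma},\qquad
\tan^2(\pi\sigma)\,(\hat s-2+\hat s^{-1})=4z,\qquad
\dot\sigma=\frac12+\frac1{\hat s-1}.
\end{equation}
In particular, $\hat s\ne1$ for $|z|\ge r$, and $\la v_R,v_L\ra=s^{-1/2}m_-^2(1-\hat s)\neq0$. For $x<y_1\le y_2<1$, define
\[
\LG(y_1,y_2)=\frac{\la Y(y_2)v_R,\,Y(y_1)v_L\ra}{\la v_R,v_L\ra},\qquad\text{so that }\LG(y,y)=1.
\]

We first approximate $\LG$ for small $x$. For $1<w_1\le w_2$, let
\[
\mu(w_1,w_2)=\frac{\la\Phi(w_2)v_R,\,f(w_1)\ra}{\la v_R,v_L\ra}.
\]
Replacing $Y$ by $\Phi_L$ on $(x,\sqrt x\,]$ and by $\Phi_R$ on $[\sqrt x,1)$ turns $\LG$ into
\begin{equation}\label{eqn::gzero}
\LG^0(y_1,y_2)=
\begin{cases}
\mu(y_1/x,\,y_2/x),&\text{if }y_2\le\sqrt x,\\[2pt]
\mu(1/y_2,\,1/y_1),&\text{if }y_1\ge\sqrt x,\\[2pt]
\dfrac{x^\sigma f_1(y_1/x)f_1(1/y_2)-s^{-1}x^{-\sigma}f_2(y_1/x)f_2(1/y_2)}{m_+^2-s^{-1}m_-^2},&\text{otherwise.}
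\end{cases}
\end{equation}
We write $\partial_1$ and $\partial_2$ for the derivatives in the two arguments. For $\LG^0$ they are taken separately in the three regions. As in Section \ref{subsec::sde}, let $\Lambda=\log(y_2/x)$ and $\Theta=\log(1/y_1)$. Put
\[
\LL=1+\log_+(1/\Lambda)+\log_+(1/\Theta).
\]

\begin{lemma}\label{lem::approximation}
Uniformly for $t$ in a compact subset of $(0,t_0]$, $|z|=r$ and $x\le x_*$,
\[
|y_1\partial_1\LG^0|\le Cx^{-3|\sigma|}\LL,\qquad|y_1\partial_1(\LG-\LG^0)|\le Cx^{1/3}\LL.
\]
\end{lemma}
\begin{proof}
\textit{First}, we examine the endpoints. Near $a\in\{x,1\}$, write $Y=G(w)|w-a|^{n/2\pi i}$ with $G$ holomorphic. The kernel and the range of $n$ are spanned by the vector $v\in\{v_L,v_R\}$ attached to $a$. So $\LG$ is singular only when both $y_1$ and $y_2$ are near $a$. Since $\la G(y_2)v,G(y_1)v\ra$ vanishes on the diagonal, there we have
\[
\LG=(\text{holomorphic})+(y_2-y_1)\log|y_j-a|\cdot(\text{holomorphic}),
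\]
where $y_j$ is the point farther from $a$. Both first derivatives of $\LG$ are thus $O(1+|\log|y_j-a||)$. The same applies to $\mu$ near $1$. Together with $\Phi(w),\,w\Phi'(w)=O(w^{|\sigma|})$ for $w\ge2$, this gives the first bound. It also gives the second when $x$ is bounded away from zero.

\textit{Next}, let $x$ be small and put $\vartheta=x^{1/2-2|\sigma|}$. On the annulus $\sqrt x/4\le|w|\le4\sqrt x$ we have $\Psi_R\Psi_L^{-1}=1+O(\vartheta)$. The Neumann series for the factorization and Cauchy's estimates give
\[
E_\pm=1+O(\vartheta),\qquad wE_\pm'=O(\vartheta),
\]
for $|w|\le\sqrt x$ and $|w|\ge\sqrt x$ respectively. Now
\[
\LG-\LG^0=\frac{\big\la\Phi_\bullet(y_2)v_R,\ (E_\bullet(y_2)^{-1}E_\bullet(y_1)-1)\,\Phi_\bullet(y_1)v_L\big\ra}{\la v_R,v_L\ra},
\]
where each subscript is chosen according to the side of $\sqrt x$ on which the argument lies. Away from the endpoints, the two solutions and their derivatives in $\log y$ are $O(x^{-3|\sigma|/2})$. Near the endpoints they gain a factor $\LL$, with one exception: $\Phi_R'(y_1)v_L$ has a simple pole at $y_1=1$. This pole is cancelled, because $E_-(y_2)^{-1}E_-(y_1)-1=O(\vartheta(y_2-y_1))$ there and $y_2-y_1\le1-y_1$. The total is $O(x^{1/2-5|\sigma|}\LL)$.
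\end{proof}

The functions in \eqref{eqn::sigma} and \eqref{eqn::upsilon} were chosen so that the following identity holds.

\begin{proposition}\label{prop::derivative}
For $t\in(0,t_0]$, $|z|=r$ and $x\le x_*$,
\[
\partial_t\log\tau=-\int_x^1\partial_1\LG(y,y)\,dy.
\]
\end{proposition}
\begin{proof}
Define $\sN$ by $\sN v_R=v_R/2$ and $\sN v_L=-v_L/2$. Then $-\partial_1\LG(y,y)=\tr(\sN Y^{-1}Y')(y)$. By \eqref{eqn::flow}, the upper left entry of $\sN$ is $(1-\hat s)^{-1}-1/2=-\dot\sigma$.

\textit{First}, we find how the monodromy moves with $t$. Continue $Y$ from the upper to the lower half-plane across $(-\infty,0)$. Its boundary values satisfy $Y_+=Y_-g$, with constant matrices $g=g_0,g_A,g_1$ on $(0,x)$, $(x,1)$, $(1,\infty)$. The matrices $g_0$ and $g_1$ are unipotent, and $g_A=e^{-2\pi i\sigma\sJ}$. By Lemma \ref{lem::threepoint}(1), the monodromies around $x$ and $1$ are
\[
g_A^{-1}g_0=1+\pi i\sigma\la v_L,\cdot\ra v_L,\qquad g_1^{-1}g_A=1-\pi i\sigma\la v_R,\cdot\ra v_R.
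\]
By \eqref{eqn::flow},
\[
\tr(g_1^{-1}g_0)=2-\pi^2\sigma^2\la v_R,v_L\ra^2=2-4z.
\]
This trace differs from $2$ and does not depend on $t$. It determines the unipotent pair $(g_0,g_1)$ up to conjugation. So, locally in $t$, we can multiply $Y$ on the right by a smooth matrix function of $t$ that makes $g_0$ and $g_1$ constant.

In this frame, the traces of $g_A^{-1}g_0$ and $g_1^{-1}g_A$ remain equal to $2$. Differentiating, we see that $v_L$ and $v_R$ are eigenvectors of $g_A^{-1}\dot g_A$. Hence $g_A^{-1}\dot g_A=2\pi i\kappa\sN$ for a scalar $\kappa$. Traces do not depend on the frame, so
\[
-4\pi\dot\sigma\sin2\pi\sigma=\partial_t\tr g_A=2\pi i\kappa\tr(g_A\sN)=-4\pi\kappa\dot\sigma\sin2\pi\sigma.
\]
Thus $\kappa=1$.

\textit{Second}, we show that the difference of the two sides does not depend on $x$. Move the singularities to real points $a_1<a_2<a_3<a_4$, and normalize $Y(\infty)=1$. The matrix $\Omega=(\partial_tY)Y^{-1}$ is holomorphic off $[a_2,a_3]$ and vanishes at $\infty$. It grows at most like a power of the logarithm at $a_2$ and $a_3$, and its jump across the interval is $2\pi i\,Y\sN Y^{-1}$. Hence
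\[
\Omega(w)=\int_{a_2}^{a_3}\frac{Y\sN Y^{-1}(y)}{y-w}\,dy.
\]
Since $\partial_t\LA=\Omega'+[\Omega,\LA]$, we have $\partial_t\frac12\tr\LA^2=\tr(\LA\Omega')$. Take the residue at $a_1$ and use both equations in \eqref{eqn::schlesinger}:
\[
\partial_{a_1}\partial_t\log\tau=\int_{a_2}^{a_3}\frac{\tr(\LA^{(1)}Y\sN Y^{-1})}{(y-a_1)^2}\,dy
=\partial_{a_1}\int_{a_2}^{a_3}\tr(\sN Y^{-1}Y')\,dy.
\]
Moving $a_1$ changes the cross-ratio, so the claim follows.

\textit{Finally}, we let $x\to0$. Put $\rho=x^{-1/2}$. By Lemma \ref{lem::approximation} and $\mu(w,w)=1$,
\[
\int_x^1\partial_1\LG(y,y)\,dy=2\int_1^\rho\partial_1\mu(w,w)\,dw+o(1).
\]
The coefficient matrix of the three-point system is $\sigma$ times a fixed traceless matrix. Therefore
\[
\la\Phi v_R,f'\ra=\sigma\,\frac{d}{dw}\la\Phi v_R,\partial_\sigma f\ra.
\]
There is no boundary term at $w=1$, because $f(1)$ does not depend on $\sigma$. At $w=\rho$, we may replace $\Phi$ by $w^{\sigma\sJ}$ with error $o(1)$. Using \eqref{eqn::flow} once more, we get
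\[
\int_1^\rho\partial_1\mu(w,w)\,dw=\sigma\big(\dot\sigma+\tfrac12\big)\big(\log\rho+\chi(\sigma)\big)+\sigma\big(\dot\sigma-\tfrac12\big)\big(\log\rho+\chi(-\sigma)\big)+o(1).
\]
By \eqref{eqn::upsilon}, this is $-\frac12\partial_t\log(\Upsilon x^{\sigma^2})+o(1)$. Also $\partial_t\log\LD\to0$, by Lemma \ref{lem::parameters}(2) and Cauchy's estimate. So the difference of the two sides is zero.
\end{proof}

\subsection{Integration over the contour}

For fixed $z$, the product $\tau\LG$ contains a term of order $x^{\sigma^2}(y_2/y_1)^\sigma$, and so it is unbounded. Define the \textbf{observable}
\[
F(t,x;y_1,y_2)=\frac1{2\pi i}\oint_{|z|=r}\tau\,\LG(y_1,y_2)\,\frac{dz}z.
\]
It is smooth on $\{x\le y_1\le y_2<1,\ y_2>x\}$. We also view it as a M\"obius invariant function of the six points $a_1,a_2,y_1,y_2,a_3,a_4$.

\begin{proposition}\label{prop::observable}
For $t\in(0,t_0]$ and $x=e^{-X}\le x_*$, we have the following.
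\begin{enumerate}
\item[(1)] $F(t,x;y,y)=\tilde u(t,X)$ and $\partial_t\tilde u(t,X)=-\int_x^1\partial_{y_1}F(t,x;y,y)\,dy$.
\item[(2)] As a function of six points,
\[
\Big(2\partial_{y_1}^2+\frac{2}{y_2-y_1}(\partial_{y_1}+\partial_{y_2})+\sum_j\frac2{a_j-y_1}\partial_{a_j}\Big)F=0.
\]
\item[(3)] For $t$ in a compact subset of $(0,t_0]$, there are $C,c>0$ such that
\[
|y_1\partial_{y_1}F|\le Cx^c\LL,\qquad|F-\tilde u(t,X)|\le Cx^c\,\ell_2\,(1+\log_+(1/\ell_2)),
\]
where $\ell_2=\log(y_2/y_1)$. In particular, $F$ is bounded and tends to zero uniformly as $x\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Item (1) follows from Proposition \ref{prop::derivative}.

Item (2) is Dub\'edat's computation \cite{Dub}. The operator generates $\SLE_4$ from $y_1$ to $y_2$, and it is M\"obius covariant \cite{ScW}. So we may take $y_2=\infty$, and it suffices to treat the matrix $\tau Y(y_1)$. We have $Y''=(\LA'+\LA^2)Y$, and $\LA^2$ is the scalar $\frac12\tr\LA^2$. By \eqref{eqn::schlesinger},
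\[
\sum_j\frac{\partial_{a_j}(\tau Y)}{a_j-y_1}=-\tau(\LA'+\LA^2)Y.
\]
The two terms cancel.

We turn to (3). On the contour, $\Upsilon x^{\sigma^2}$ is bounded. By Lemmas \ref{lem::parameters}(2) and \ref{lem::approximation},
\[
\tau\,y_1\partial_1\LG=\Upsilon x^{\sigma^2}\,y_1\partial_1\LG^0+O(x^{1/3}\LL).
\]
Now observe that
\[
\frac{v_R}{\la v_R,v_L\ra}=\frac{(s^{-1}m_-,\,-m_+)}{m_+^2-s^{-1}m_-^2},
\]
where the denominator does not vanish because $\hat s\neq1$. So, in each of the three cases of \eqref{eqn::gzero}, the main term is holomorphic for $|z|\ge r$, including at $z=\infty$. Its average over the contour is its value at $z=\infty$, where $\sigma=t/2>0$ and $1/s=0$.

At that point $\Upsilon x^{\sigma^2}=\LN(t)x^{t^2/4}$. The third expression in \eqref{eqn::gzero} becomes $x^\sigma f_1(y_1/x)f_1(1/y_2)/m_+^2$. This function and its derivative in $\log y_1$ are $O((y_1/y_2)^\sigma)$. For the first two cases,
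\[
\mu(w_1,w_2)=-\la\Phi_-(w_2),f(w_1)\ra/m_+.
\]
Only the decaying column $\Phi_-=O(w^{-\sigma})$ appears. Thus $w_1\partial_1\mu$ and $w_2\partial_2\mu$ are $O((w_1/w_2)^\sigma)$ for $w_2\ge2$. For $w_2\le2$ they are $O(1+|\log(w_2-1)|)$, as in the proof of Lemma \ref{lem::approximation}. In all cases $|y_1\partial_1\LG^0|\le C\LL$ at $z=\infty$.

This proves the first bound. The second follows by integrating in $y_1$ from the diagonal. The last assertion follows from $\ell_2\le X$ and \eqref{eqn::candidate}.
\end{proof}

\section{The law of the distance}\label{sec::proofs}

\subsection{The observable along a level line}

\begin{proposition}\label{prop::consistency}
As $\eps\to0$, uniformly for $(t,X)$ in a compact subset of $(0,t_0]\times[X_*,\infty)$,
\[
Q_\eps[\tilde u(t,\cdot)](X)=\tilde u(t,X)+\eps\,\partial_t\tilde u(t,X)+o(\eps).
\]
\end{proposition}
\begin{proof}
We use the notation of Section \ref{subsec::sde}, and evaluate $F(t,x;y_1,y_2)$ along the curve, with $t$ fixed.

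\textit{First}, we derive an exact identity. The drift of $\mathsf W$ in \eqref{eqn::sle} is $dV^R-\eps(dV^R-dV^L)$. Without the term in $\eps$, the process $F$ would be a local martingale, by Proposition \ref{prop::observable}(2). The derivative of $\log y_1$ with respect to $\mathsf W$ is $\mathsf k$. So It\^o's formula and \eqref{eqn::sde} give
\[
dF=d(\text{local martingale})-\eps\,(y_1\partial_{y_1}F)\,d\Lambda\qquad\text{on }(0,T).
\]
Proposition \ref{prop::observable}(3) has the following consequences.
\begin{enumerate}
\item[(a)] The process $F$ is bounded, and it starts from $\tilde u(t,X(I))$.
\item[(b)] At time $T$ it converges to $\tilde u(t,X(I\cup\eta_I))$. Indeed, $x\to0$ if the curve hits $B$, and $\ell_2\to0$ otherwise.
\item[(c)] We have $|y_1\partial_{y_1}F|\le Ce^{-c\Lambda}(1+\Lambda^{-1/4}+\Theta^{-1/4})$. By Lemma \ref{lem::estimates}(2), the factor in parentheses, set to zero after $T$, is bounded in $L^2(\PP\otimes e^{-c\Lambda}d\Lambda)$, uniformly in $\eps$.
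\end{enumerate}
Combining these three facts, we obtain
\begin{equation}\label{eqn::ito}
\frac{Q_\eps[\tilde u(t,\cdot)](X(I))-\tilde u(t,X(I))}{\eps}=-\E\int_0^{X(I\cup\eta_I)}(y_1\partial_{y_1}F)\,d\Lambda.
\end{equation}

\textit{Next}, we pass to the limit along any sequence with $\eps\to0$ and $(t,X(I))\to(t',X')$. We use $\Lambda$ as the time parameter. By Proposition \ref{prop::onestep}(3), the terminal time tends to $X'$ in probability, and so does $X$ at all times. By \eqref{eqn::sde}, the nonnegative process $\ell_2$, stopped at time $\Lambda$, has mean at most $\eps\Lambda$. Hence, for each fixed $\Lambda\in(0,X')$,
\[
(x,y_1,y_2)\to(e^{-X'},e^{\Lambda-X'},e^{\Lambda-X'})\quad\text{in probability.}
\]
By (c), the integrands in \eqref{eqn::ito} are uniformly integrable. So the right-hand side converges to $-\int_{e^{-X'}}^1\partial_{y_1}F(t',e^{-X'};y,y)\,dy$. This is $\partial_t\tilde u(t',X')$, by Proposition \ref{prop::observable}(1).
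\end{proof}

\subsection{Identification of the law}\label{subsec::conclusion}

We now compare $u$ and $\tilde u$, as in the convergence proof for a monotone approximation scheme \cite{BS}.

\begin{proposition}\label{prop::smalltime}
We have $u(t,X)=\tilde u(t,X)$ for $0<t<t_0$ and $X>X_*$.
\end{proposition}
\begin{proof}
Fix $\iota>0$. By Proposition \ref{prop::consistency}, we have $Q_\eps[\tilde u(t,\cdot)](X\pm2\eps^2)=\tilde u(t+\eps,X)+o(\eps)$, uniformly on compact sets.

\textit{First}, we show that $u\le\tilde u$. Fix $\theta>0$. By Lemma \ref{lem::thin} and \eqref{eqn::candidate}, there is $R$ such that $u(\theta,R)\le\iota$ and $\tilde u\ge-\iota$ on $[0,t_0]\times[R,\infty)$. Let $\theta'\in(0,t_0-t)$ be so small that $\tilde u(\theta',\cdot)\ge1-\iota$ on $[X_*,R]$. Set
\[
e_n=\sup_{X\ge X_*+2n\eps^2}\big(u(\theta+n\eps,X)-\tilde u(\theta'+n\eps,X)\big)_+.
\]
The difference is at most $2\iota$ when $n=0$ or $X\ge R$. For $X\le R$, apply Proposition \ref{prop::onestep}(2) and the positivity of $Q_\eps$. This gives
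\[
e_{n+1}\le\max(2\iota,\ e_n+o(\eps)),
\]
uniformly for $n\le t/\eps$. Taking $n=\lfloor t/\eps\rfloor$ and letting $\eps\to0$, we get $u(t+\theta,X)\le\tilde u(t+\theta',X)+2\iota$. Let $\theta'$, $\iota$ and $\theta$ tend to zero in this order, and use the right-continuity of $u$ in $t$.

\textit{Next}, we show that $u\ge\tilde u$. By \eqref{eqn::candidate}, for all small $\theta'>0$ we have $\tilde u(\theta',\cdot)\le1+\iota$ on $[X_*,\infty)$. Choose $R$ such that $|\tilde u|\le\iota$ on $[\theta',t_0]\times[R,\infty)$. Set
\[
e_n=\sup_{X\ge X_*}\big(\tilde u(\theta'+n\eps,X)-u^+(n(\eps-\eps^2),X)\big)_+.
\]
Then $e_0\le\iota$ by \eqref{eqn::start}, and Proposition \ref{prop::onestep}(1) gives $e_{n+1}\le\max(\iota,e_n+o(\eps))$. Taking $n=\lceil t/(\eps-\eps^2)\rceil$ and letting $\eps\to0$, we get $u(t,X)\ge\tilde u(t+\theta',X)-\iota$. Let $\theta'$ and then $\iota$ tend to zero.
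\end{proof}

\begin{proof}[Proof of Theorem \ref{thm::main}]
Given $x$, choose $x_*\in(x,1)$ and put $X=\log(1/x)$. For $t<t_0$, formula \eqref{eqn::main} is Proposition \ref{prop::smalltime}, since the contour can be enlarged by Lemma \ref{lem::parameters}.

We next prove analyticity. For $0<t<t_0$, the function $u(t,\cdot)$ is continuous on $(X_*,\infty)$, so it agrees there with $u^+(t,\cdot)$. Proposition \ref{prop::markov} holds for any radius, and it becomes
\[
u(t'+t,X)=\E[\tilde u(t,X_{t'})]\qquad\text{for all }t'>0.
\]
By \eqref{eqn::candidate}, $\tilde u$ is holomorphic and bounded in the sector $\{0<|t|<t_0,\ |\arg t|<\pi/4\}$, uniformly in its second argument. So $u(\cdot,X)$ extends holomorphically to every translate of this sector by $t'>0$. Near zero it equals $\tilde u(\cdot,X)$. It is therefore real analytic on $[0,\infty)$.

Finally, fix a non-integer $t>0$. Take the path in \eqref{eqn::upsilon} so close to the real axis that it stays in the domain of this extension. For large $|z|$, the choice of the path does not affect $\Upsilon$. When $R$ is large and $|z|=R$, the number $2\sigma$ stays away from the nonzero integers along the path, and $\tau$ is holomorphic in $t'$ near the path. Both sides of \eqref{eqn::main} are then holomorphic along the path, and they agree near its starting point. Hence they agree at $t$.
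\end{proof}

\subsection{Asymptotics}

\begin{proof}[Proof of Corollary \ref{cor::short}]
We expand $\tau$ modulo $t^4$ on $|z|=r$, and keep the coefficient of $z^0$. From \eqref{eqn::sigma}, \eqref{eqn::upsilon} and $\chi(\sigma)=\pi^2\sigma/3+O(\sigma^2)$,
\[
\sigma\equiv\frac t2+\frac{\pi^2t^3}{48z},\qquad
\sigma^2s\equiv\frac{4z}{\pi^2}(1+b(t))+\frac{t^2}2,\qquad
\frac{\sigma^2}s\equiv0,\qquad
\Upsilon x^{\sigma^2}\equiv1+\frac{t^2}4\log x-\frac{\pi^2t^3}{18},
\]
where $b(t)=O(t^2)$ does not depend on $z$. It follows that the terms of $\LD$ of degree at least four in $K$ have no $z^0$ coefficient modulo $t^4$. Since $\gamma_k(\sigma)=1+O(\sigma^2)$,
\[
\tr K^2\equiv\frac{\sigma^2s}4\,\phi(\sigma)-\frac{\sigma^2}2\,\phi(0),\qquad
\phi(\sigma)=\sum_{k,l\ge0}\frac{\gamma_k(\sigma)^2\gamma_l(\sigma)^2\,x^{k+l+1+2\sigma}}{(k+l+1+2\sigma)^2}.
\]
In the $z^0$ coefficient of this expression, the terms in $t^2$ cancel. What remains is $(\frac1{16}+\frac1{48})t^3\phi'(0)$, where $\phi'(0)=-2\log x\log(1-x)-4\Li_2(x)=-4\mathrm L(x)$. Therefore
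\[
\PP[D(A,B)>t]=1+\frac{t^2}4\log x-\frac{t^3}3\Big(\frac{\pi^2}6-\mathrm L(x)\Big)+O(t^4).
\]
We conclude by Euler's identity $\mathrm L(x)+\mathrm L(1-x)=\pi^2/6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor::long}]
The Rayleigh limit follows from Proposition \ref{prop::smalltime} and \eqref{eqn::candidate}.

Now fix a non-integer $t>0$. Take $R$ so large that $\operatorname{Re}\sigma>0$ and $|\sigma^2-t^2/4|\le1/2$ for $|z|\ge R$. Regard $\sigma$ and $s$ as independent variables, and expand $\LD=\sum_{n\in\Z}\LD_n(\sigma,x)s^n$. On the circle $|s|=|x^{-2\sigma}|$ we have $\|K\|_{\mathrm{HS}}=O(x^{1/2})$, so $\LD=1+O(x)$ there. Cauchy's estimate gives
\[
|\LD_n-\mathbf 1_{\{n=0\}}|\le Cx\,|x^{2\sigma}|^n.
\]
Since $s(t,z)$ has a simple pole at $z=\infty$, the terms with $n<0$ contribute nothing to \eqref{eqn::main}. On $|z|=R$, the terms with $n\ge0$ add up to $1+O(x)$. The average of $\Upsilon x^{\sigma^2}$ over the contour is $\LN(t)x^{t^2/4}$, and the error is $O(x^{t^2/4+1/2})$.
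\end{proof}

\end{document}
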